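\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\CC{\mathbf{C}}
\def\PP{\mathbb{P}}
\def\G{\Gamma}
\def\g{\gamma}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
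\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\spn}{span}

\title{A converse to the Klein--Maskit combination theorem:\\ Arithmeticity and maximal Anosov subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\G$ be a Zariski dense discrete subgroup of $\SO_0(p,q)$, $q\ge2$, which contains an arithmetic lattice $\Sigma$ of simplest type in a standard copy of $\SO_0(m,1)$, $m\ge3$. We prove that either the limit set of $\G$ satisfies, relative to that of $\Sigma$, the closed form of the antipodality condition of the Klein--Maskit combination theorem, or $\G$ is an arithmetic lattice. For subgroups of $\SL(d,\R)$ and $m\ge5$, we prove that failure of the same condition forces the adjoint traces of $\G$ to be algebraic. As a consequence, $\SL(d,\R)$, $d\ge7$, and $\SO_0(p,q)$, $p\ge4$, $q\ge2$, contain Zariski dense Anosov subgroups which are maximal among all discrete subgroups.
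\end{abstract}

A convex cocompact Kleinian group which is not a lattice can always be enlarged: by the Klein--Maskit combination theorem \cite{Maskit}, it is a free factor of a bigger discrete group. Dey and Kapovich \cite{DK}, sharpening their earlier work with Leeb \cite{DKL}, extended the combination theorem to Anosov subgroups of semisimple Lie groups. In their theorem, disjointness of the two ping-pong sets is replaced by the stronger requirement that these sets be \emph{antipodal}. Antipodality of the limit sets is clearly necessary if the combined group is to be Anosov. It is far less clear that it has any bearing on mere discreteness. Indeed, Dey and Hurtado \cite{DH} constructed infinitely generated discrete subgroups whose limit set is the whole Furstenberg boundary.

The purpose of this article is to show that, once a discrete group contains an arithmetic hyperbolic lattice of the appropriate kind, even a $3$-dimensional one, antipodality \emph{is} necessary in its closed form, the only exceptions being arithmetic lattices of the ambient group.

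\medskip
Let $V=W\oplus C$ be a finite-dimensional real vector space, let $\pi:V\to W$ be the projection, and let $W$ carry a form $\<\cdot,\cdot\>$ of signature $(m,1)$, $m\ge3$. We let $\SO_0(W)$ act trivially on $C$, and we fix an arithmetic lattice $\Sigma<\SO_0(W)$ \emph{of simplest type} over a number field $k\subset\R$. This means that $\Sigma$ comes from a quadratic form over $k$, see Section~\ref{sec:boosts}. It need not be cocompact. We consider two ambient groups $G$:
\begin{itemize}\itemsep0em
\item In the \emph{orthogonal case}, the form is the restriction of a form of signature $(p,q)$, $q\ge2$, on $V$, we have $C=W^\perp$, and $G=\SO_0(p,q)$.
\item In the \emph{linear case}, $G=\SL(V)$.
\end{itemize}
The limit flags of $\Sigma$ consist of a null line $\R\xi\subset W$ and the hyperplane $\{v\mid\<\xi,\pi v\>=0\}$. A point $[v]\in\PP(V)$ lies on none of these hyperplanes if and only if $\<\pi v,\pi v\><0$. For a null line in the orthogonal case, this says exactly that $[v]$ is antipodal to the limit set of $\Sigma$. The closed form of this condition defines the set
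\[
\cD\coloneqq\{[v]\in\PP(V)\mid \<\pi v,\pi v\>\le0\}.
\]
We write $\Lambda(\G)\subset\PP(V)$ for the limit set of a subgroup $\G<G$, see Section~\ref{sec:limit}. The main result is the following.

\begin{maintheorem}[Arithmeticity]\label{thm:A}
Let $G=\SO_0(p,q)$, $q\ge2$, and let $\G<G$ be a Zariski dense discrete subgroup containing $\Sigma$. Then either $\Lambda(\G)\subset\cD$, or $\G$ is an arithmetic lattice in $G$.
\end{maintheorem}

The group $\G$ is not assumed to be finitely generated, and $p,q$ may be arbitrarily large compared with $m$. The combination theorem shows that the first alternative is sharp, see Remark~\ref{rem:sharp}. In the linear case we obtain a weaker conclusion; we do not know whether $\G$ must then be a lattice.

\begin{maintheorem}[Algebraicity]\label{thm:B}
Let $G=\SL(V)$ and $m\ge5$, and let $\G<G$ be a Zariski dense discrete subgroup containing $\Sigma$. Then either $\Lambda(\G)\subset\cD$, or $\tr\Ad(\g)\in k$ for all $\g\in\G$.
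\end{maintheorem}

These theorems lead to Anosov subgroups which cannot be enlarged in any way.

\begin{maintheorem}[Maximal Anosov subgroups]\label{thm:C}
Let $G$ be $\SL(d,\R)$ with $d\ge7$, or $\SO_0(p,q)$ with $p\ge4$, $q\ge2$. Then $G$ contains uncountably many conjugacy classes of Zariski dense Anosov subgroups $\G$ which are maximal discrete subgroups. For each of them and for every $g\in G\setminus\G$, the group generated by $\G$ and $g$ is dense in $G$.
\end{maintheorem}

Here and below, Anosov means projective Anosov. The groups in Theorem~\ref{thm:C} are word-hyperbolic, and hence have infinite covolume.

Theorem~\ref{thm:A} belongs to the circle of ideas around a question of Nori: when is a Zariski dense discrete subgroup of $G$, which meets a subgroup $H$ in a lattice, itself a lattice? Positive answers were given by Oh \cite{Oh98} and Benoist--Miquel \cite{BM} for horospherical $H$, and by Chatterji--Venkataramana \cite{CV} for certain semisimple $H$. Counterexamples in higher rank were built by Danciger, Gu\'eritaud and Kassel \cite[Corollary 1.9]{DGK} from a combination theorem. For our pairs $(G,H)$, Theorem~\ref{thm:A} decides the question in terms of the limit set. It also answers \cite[Question 1.1]{DH}, on groups with full limit set, for the subgroups of $\SO_0(p,q)$ containing $\Sigma$; see Corollary~\ref{cor:lattice}.

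The proof of Theorem~\ref{thm:A} has two parts. First, if antipodality fails, then some conjugates of elements of $\Sigma$ have noncompact centralizers in $\SO_0(W)$. The classical fact that centralizers have closed orbits (cf.\ \cite[Chapter I]{Rag}) then forces these centralizers to be defined over $k$. This yields many elements of $\G$ which move $W$ in just one new direction. Second, we show that each such element upgrades a lattice in an orthogonal group to a lattice in the next larger orthogonal group. This step rests on Oh's decay of matrix coefficients \cite{Oh02}. The resulting bound on the growth of non-lattices is due to Quint and Lee--Oh, see \cite[Section 7]{LO}, and Fr\k{a}czyk and Oh \cite{FO} showed that lattices of $\SO_0(n,1)<\SO_0(n,2)$ attain it. We exceed the bound by ping-pong with a divergent subgroup, in the spirit of Dal'Bo, Otal and Peign\'e \cite{DOP}.

\subsubsection*{Organization of the paper}

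Section~\ref{sec:prelim} collects notation and two elementary lemmas. The two parts of the argument are carried out in Sections~\ref{sec:rat} and~\ref{sec:growth}, and are put together in Section~\ref{sec:proofA}. Theorem~\ref{thm:B} is proven in Section~\ref{sec:traces}. Section~\ref{sec:cons} contains the consequences, including Theorem~\ref{thm:C}.

\section{Preliminary notions and results}\label{sec:prelim}

\subsection{Notation}

A nonzero vector $v$ is \emph{spacelike}, \emph{null} or \emph{timelike} if $\<v,v\>$ is positive, zero or negative. Let $U$ be a nondegenerate subspace of $W$ or, in the orthogonal case, of $V$. We write $H_U<G$ for the group $\SO_0(U)$, extended by the identity on the orthogonal complement of $U$ (and on $C$, if $U\subset W$). Thus $\Sigma$ is a lattice in $H_W$.

For $g\in\SL(V)$, we define two endomorphisms of $W$,
\[
A_g\coloneqq\pi g|_W,\qquad B_g\coloneqq(A_{g^{-1}})^*,
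\]
where $*$ is the adjoint with respect to $\<\cdot,\cdot\>$. Thus
\begin{equation}\label{eqn:B}
\<B_gx,w\>=\<x,\pi g^{-1}w\>\qquad\text{for all }x,w\in W.
\end{equation}
In the orthogonal case, $B_g=A_g$ for all $g\in G$.

Recall that a Zariski dense subgroup of $G$ is either discrete or dense, because the Lie algebra of its closure is an ideal.

\subsection{Limit sets}\label{sec:limit}

\begin{definition}
The \emph{limit set} $\Lambda(\G)\subset\PP(V)$ of a subgroup $\G<G$ is the set of images of the rank one endomorphisms lying in the closure of $\R\G$. The limit set for the dual action is denoted by $\Lambda^*(\G)\subset\PP(V^*)$.
\end{definition}

These sets are closed and $\G$-invariant, and they do not change on passing to a subgroup of finite index. For Zariski dense subgroups and for Anosov subgroups, $\Lambda(\G)$ is the usual limit set in $\PP(V)$. In the orthogonal case, it consists of null lines, and the form identifies it with $\Lambda^*(\G)$.

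\begin{lemma}\label{lem:cover}
Suppose that $\G$ acts irreducibly on $V$. Let $O\subset\PP(V)$ be an open set meeting $\Lambda(\G)$, and let $x\in\PP(V)$. Then $\G$ is covered by finitely many left translates of the set $\{g\in\G\mid gx\in O\}$.
\end{lemma}

\begin{proof}
Let $c_n\g_n\to T$, where $c_n\in\R$, $\g_n\in\G$, and $T$ has rank one and image in $O$. Given $y\in\PP(V)$, irreducibility provides $h\in\G$ such that $hy\not\subset\ker T$. Then $\g_nhy\in O$ for large $n$. So the $\G$-translates of $O$ cover $\PP(V)$, and finitely many of them, $h_1O,\dots,h_rO$, suffice. For each $\g\in\G$, there is an $i$ with $h_i^{-1}\g x\in O$.
\end{proof}

For a nonzero $\xi\in W$, put
\[
\cG_\xi\coloneqq\{g\in\G\mid A_g\xi\text{ is spacelike}\}.
\]
Taking for $O$ the complement of $\cD$, we obtain:

\begin{corollary}\label{cor:cover}
If $\G<G$ is Zariski dense and $\Lambda(\G)\not\subset\cD$, then $\G$ is covered by finitely many left translates of $\cG_\xi$. In particular, $\cG_\xi$ is Zariski dense in $G$.
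\end{corollary}

\subsection{Boosts}\label{sec:boosts}

The assumption on $\Sigma$ is the following. The field $k$ is totally real, $W=W_k\otimes_k\R$, the form is $k$-valued on $W_k$ and is definite at all the other real places of $k$, and $\Sigma$ is commensurable with the stabilizer in $H_W$ of an $\mathcal O_k$-lattice in $W_k$. After passing to a subgroup of finite index, we assume that $\Sigma$ preserves $W_k$. Vectors of $W_k$, and subspaces spanned by such vectors, are called \emph{rational}.

\begin{definition}
Let $P$ be a plane of signature $(1,1)$. A nontrivial element of $H_P\cong\R$ is called a \emph{boost} in $P$. We say that $P$ is a \emph{boost plane} of a group if that group contains a boost in $P$.
\end{definition}

\begin{lemma}\label{lem:boost}
Let $z\in W_k$ be timelike. The vectors $x\in W_k$ for which $\spn(z,x)$ is a boost plane of $\Sigma$ are dense in $W$.
\end{lemma}

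\begin{proof}
For $x\in W_k\setminus kz$, the plane $P=\spn(z,x)$ has signature $(1,1)$. Suppose that $P$ contains no rational null vector. Then $\SO(P)$ is the norm one torus of a quadratic extension of $k$ which splits at exactly one real place. By Dirichlet's unit theorem, $\Sigma\cap H_P$ is infinite.

If $k\ne\Q$, then $W_k$ has no null vectors, and we are done. If $k=\Q$, we need the number $\<z,x\>^2-\<z,z\>\<x,x\>$ to be a nonsquare. This is a quadratic form in $x$ of rank $m\ge3$. Hence, for some prime $\ell$, it takes every value in $\Q_\ell$. The nonsquares in $\Q_\ell$ form an open set, and weak approximation completes the proof.
\end{proof}

\section{Rationality}\label{sec:rat}

The result of this section holds in both the orthogonal and the linear case.

\begin{proposition}[Rationality]\label{prop:rat}
Let $\G<G$ be a discrete subgroup containing $\Sigma$, let $g\in\G$, and let $P\subset W$ be a boost plane of $\Sigma$. Suppose that the subspace
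\[
Z\coloneqq(A_gP+B_gP)^\perp\subset W
\]
contains a timelike vector and has dimension at least $2$. Then $Z$ is rational.
\end{proposition}

\begin{proof}
Let $\delta_0\in\Sigma$ be a boost in $P$, and put $\delta\coloneqq g\delta_0g^{-1}\in\G$. The image of $\delta-1$ is $gP$, and its kernel is $\{v\mid\pi g^{-1}v\perp P\}$. By hypothesis, $A_gP+B_gP$ is positive definite.

We first claim that $H_Z$ is a subgroup of finite index in the centralizer of $\delta$ in $H_W$. Let $h\in H_Z$. The image of $h-1$ lies in $Z$, and $Z\subset\ker(\delta-1)$ by \eqref{eqn:B}. The image of $\delta-1$ lies in $A_gP\oplus C\subset\ker(h-1)$. Hence $h$ commutes with $\delta$.

Conversely, let $h\in H_W$ commute with $\delta$, and let $\xi_\pm$ span the two null lines of $P$. Then $h$ multiplies each eigenvector $g\xi_\pm$ of $\delta$ by a scalar. If this vector is not in $W$, the scalar is $1$, because $h$ acts trivially on $V/W$. If it is in $W$, then it lies in $A_gP$ and is spacelike, so the scalar is $\pm1$. Suppose that both scalars are $1$. Then $h$ fixes $gP$ pointwise and preserves $\ker(\delta-1)$, so it preserves the linear forms $\<x,\pi g^{-1}\cdot\>$, $x\in P$. It follows that $h$ fixes $A_gP$ and $B_gP$ pointwise, that is, $h\in H_Z$. The claim is proven.

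Let $Z_0$ be the span of the rational vectors of $Z$. Since $Z$ is spanned by its null vectors, it suffices to show that every null vector $\nu\in Z$ lies in $Z_0$. If the line $\R\nu$ is a parabolic fixed point of $\Sigma$, then it is the image of $(u-1)^2$ for a unipotent $u\in\Sigma$, and so it is rational.

Otherwise, as $\Sigma$ is a lattice, $\R\nu$ is a conical limit point of $\Sigma$. Take a one-parameter group of boosts in $H_Z$ with attracting line $\R\nu$. It contains a sequence $h_n$, diverging in the positive direction, for which there are $\sigma_n\in\Sigma$ with $\sigma_n^{-1}h_n$ bounded. The elements
\[
\sigma_n^{-1}\delta\sigma_n=(\sigma_n^{-1}h_n)\,\delta\,(\sigma_n^{-1}h_n)^{-1}
\]
form a bounded sequence in the discrete group $\G$. After extraction, they are all equal. By the claim, after a further extraction, $\kappa_n\coloneqq\sigma_n\sigma_1^{-1}$ lies in $\Sigma\cap H_Z$ for all $n$. Then $(\kappa_n-1)W$ is a rational subspace of $Z$, and so it lies in $Z_0$. On the other hand, $h_n^{-1}\kappa_n$ is bounded, so a subsequence of $(\kappa_n-1)|_W/\|h_n\|$ converges to an endomorphism with image $\R\nu$. Therefore $\nu\in Z_0$.
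\end{proof}

\section{Growth}\label{sec:growth}

In this section, $E$ is a quadratic space of signature $(a,b)$ with $a\ge3$ and $b\ge2$. We put $d=a+b$ and $L=\SO_0(E)$. No arithmetic assumption is made.

\begin{theorem}[Adding one dimension]\label{thm:step}
Let $E'\subset E$ be a nondegenerate hyperplane of signature $(a',b')$ with $a'\ge3$. Let $\G<L$ be a discrete subgroup such that $\G\cap\SO_0(E')$ is a lattice in $\SO_0(E')$. If $\G$ does not preserve $E'$, then $\G$ is a lattice in $L$.
\end{theorem}

The plan is to compare two estimates for a Poincar\'e series. For a non-lattice, the series converges at every exponent larger than $d-3$. The lattice in $\SO_0(E')$ makes it diverge at $d-3$, and a single additional element pushes the divergence beyond $d-3$.

Fix an orthogonal basis of $E$ consisting of vectors of square $\pm1$, and use it to define a Euclidean norm. Let $K<L$ be the maximal compact subgroup preserving this norm, and let $r=\min(a,b)$. Denote by $s_1(g)\ge\dots\ge s_r(g)\ge1$ the $r$ largest singular values of $g\in L$. For $\alpha\ge d-4$, put
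\[
N_\alpha(g)\coloneqq s_1(g)^\alpha\prod_{i=2}^r s_i(g)^{d-2i}.
\]
The exponents are nonincreasing and nonnegative. Hence $N_\alpha$ is a product of nonnegative powers of the operator norms $\|\wedge^ig\|$, and
\begin{equation}\label{eqn:submult}
N_\alpha(gh)\le N_\alpha(g)N_\alpha(h).
\end{equation}

We use the following case of \cite[Theorem 1.1]{Oh02}, which corresponds to the strongly orthogonal pair of roots $e_1\pm e_2$. \emph{For every $\varepsilon>0$ there is a constant $c_\varepsilon$ such that, for every unitary representation of $L$ without nonzero invariant vectors and every $K$-invariant vector $f$,}
\begin{equation}\label{eqn:oh}
|(gf,f)|\le c_\varepsilon\,s_1(g)^{-1+\varepsilon}\,\|f\|^2\qquad\text{for all }g\in L.
\end{equation}
The next lemma is a form of the bound in \cite[Section 7]{LO}; we include the short proof.

\begin{lemma}\label{lem:converge}
If $\G<L$ is discrete and of infinite covolume, then $\sum_{\g\in\G}N_\alpha(\g)^{-1}<\infty$ for all $\alpha>d-3$.
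\end{lemma}

\begin{proof}
Let $F$ be a compact $K$-bi-invariant neighborhood of $1\in L$, and put $f(\G x)=\sum_{\g\in\G}\mathbf 1_F(\g x)$. This is a $K$-invariant vector of $L^2(\G\backslash L)$, a representation without nonzero invariant vectors. Unfolding and using \eqref{eqn:submult}, we get
\[
\int_L\frac{(gf,f)}{N_\alpha(g)}\,dg=\sum_{\g\in\G}\int_F\int_{x^{-1}\g^{-1}F}\frac{dg}{N_\alpha(g)}\,dx\ \ge\ c\sum_{\g\in\G}\frac1{N_\alpha(\g)}
\]
for some $c>0$. In the Cartan coordinates $v_i=\log s_i$, the density of the Haar measure is at most a constant times $\exp\sum_{i=1}^r(d-2i)v_i$. By \eqref{eqn:oh}, the left side is therefore at most a constant times
\[
\int_0^\infty v_1^{\,r-1}e^{(d-3+\varepsilon-\alpha)v_1}\,dv_1,
\]
which is finite for small $\varepsilon$.
\end{proof}

\begin{lemma}[Ping-pong]\label{lem:semigroup}
Under the hypotheses of Theorem~\ref{thm:step}, there is a subset $S\subset\G$ which freely generates a semigroup and satisfies $\sum_{s\in S}N_{d-3}(s)^{-1}=\infty$.
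\end{lemma}

\begin{proof}
Put $H=\SO_0(E')$ and $\Delta=\G\cap H$. Since $a'\ge3$ and $b'\ge1$, the Lie group $H$ is simple and noncompact. As $E'$ is spanned by null vectors, there are $g\in\G$ and a null vector $\xi_+\in E'$ such that $g\xi_+\notin E'$. The orthogonal projection of $g\xi_+$ to $E'$ is nonzero, because the line $E'^\perp$ is not null. So we can choose a null vector $\xi_-\in E'$ with $\<\xi_+,\xi_-\>=1$ and $\<g\xi_+,\xi_-\>\ne0$.

Let $E_0=\{\xi_+,\xi_-\}^\perp$ and $E_0'=E_0\cap E'$; note that $\dim E_0'=d-3$. The map
\[
x\mapsto\big[\xi_++x-\tfrac12\<x,x\>\xi_-\big]
\]
identifies $E_0$ with the set of null lines which are not orthogonal to $\xi_-$. In this chart, the boost $a_t\in H$ with $a_t\xi_\pm=e^{\pm t}\xi_\pm$ acts by $y\mapsto e^{-t}y$. The translations $n_x:y\mapsto y+x$, $x\in E_0'$, form a horospherical subgroup of $H$, and $a_t^{-1}n_xa_t=n_{e^tx}$.

The point $g\cdot0$ lies in $E_0\setminus E_0'$. Hence there are a closed Euclidean ball $B\subset E_0$ of radius $2\rho$ about $0$, a bounded symmetric open neighborhood $U$ of $1\in H$, and a compact set $D$ such that
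\[
UgB\subset D\subset E_0\setminus E_0'.
\]
Let $B'$ be the ball of radius $\rho$ about $0$ in $E_0'$. By mixing, the expanding horospherical pieces $\{\Delta n_xa_t\mid x\in B'\}$ become equidistributed in $\Delta\backslash H$ as $t\to\infty$; see \cite[Section 2]{KM}. So, for all large $t$, the Lebesgue measure of the set
\[
\{x\in B'\mid\Delta\cap n_xa_tU\ne\emptyset\}
\]
is bounded below by a positive constant. Let $X_t$ be a maximal subset of this set whose points are at mutual distances larger than $e^{-t}\operatorname{diam}D$. Then $|X_t|\ge c\,e^{(d-3)t}$, with $c>0$ independent of $t$. For $x\in X_t$, pick $\g_{t,x}\in\Delta\cap n_xa_tU$ and put $s_{t,x}\coloneqq\g_{t,x}\,g$. By construction and by \eqref{eqn:submult},
\[
s_{t,x}B\subset x+e^{-t}D,\qquad N_{d-3}(s_{t,x})\le c'e^{(d-3)t},
\]
with $c'$ independent of $t$ and $x$.

Fix a large $t_0$, and let $S$ consist of the elements $s_{t,x}$ with $t\in\{t_0,2t_0,\dots\}$ and $x\in X_t$. The corresponding sets $x+e^{-t}D$ lie in $B$, and they are pairwise disjoint. For equal values of $t$, this follows from the choice of $X_t$. For different values of $t$, it holds because the distance to $E_0'$ is pinched between positive constants on $D$, and $t_0$ is large. Thus the elements of $S$ map $B$ to pairwise disjoint subsets of $B$, so they freely generate a semigroup. Each value of $t$ contributes at least $c/c'$ to the sum in the statement.
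\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
By Lemma~\ref{lem:semigroup} and continuity in $\alpha$, there are a finite subset $S_0\subset S$ and a number $\alpha>d-3$ such that $\sum_{s\in S_0}N_\alpha(s)^{-1}>1$. By freeness and \eqref{eqn:submult},
\[
\sum_{\g\in\G}N_\alpha(\g)^{-1}\ge\sum_{n\ge1}\Big(\sum_{s\in S_0}N_\alpha(s)^{-1}\Big)^n=\infty.
\]
By Lemma~\ref{lem:converge}, the group $\G$ has finite covolume.
\end{proof}

\section{Conclusion of the proof of Theorem \ref*{thm:A}}\label{sec:proofA}

We work in the orthogonal case. Let $\G<G$ be a Zariski dense discrete subgroup containing $\Sigma$, and assume that $\Lambda(\G)\not\subset\cD$. Let $\pi_C=1-\pi$ be the orthogonal projection to $C$. The directions in which $W$ can be enlarged are recorded by the set
\[
X\coloneqq\{\pi_Cy\mid y\in V,\text{ and $\spn(z,y)$ is a boost plane of $\G$ for some timelike $z\in W$}\}.
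\]

\begin{lemma}\label{lem:X}
The set $X$ is Zariski dense in $C$ and contains a timelike vector.
\end{lemma}

\begin{proof}
Fix a null vector $\xi\in W$. By Corollary~\ref{cor:cover}, the set $\cG$ of those $g\in\cG_\xi$ for which $A_g$ is invertible is Zariski dense in $G$. We claim that the topological closure $\overline X$ contains $\pi_Cg\xi$ for every $g\in\cG$.

Let $z_0\in W_k$ be a timelike vector so close to $\xi$ that $A_gz_0$ is spacelike. The vectors $x$ for which $A_gz_0$ and $A_gx$ span a positive definite plane form a nonempty open set. So, by Lemma~\ref{lem:boost}, there is a boost plane $P\ni z_0$ of $\Sigma$ such that $A_gP$ is positive definite. The subspace
\[
Z=W\cap(A_gP)^\perp=W\cap(gP)^\perp
\]
has signature $(m-2,1)$. Since $B_g=A_g$ and $m\ge3$, Proposition~\ref{prop:rat} shows that $Z$ is rational. In particular, $Z$ contains a rational timelike vector $z$.

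Let $\delta\in g\Sigma g^{-1}$ be a boost in $gP$; it fixes $z$. By Lemma~\ref{lem:boost}, $\spn(z,x)$ is a boost plane of $\Sigma$ for a dense set of $x\in W$. Conjugating by $\delta$, we see that $\spn(z,\delta x)$ is a boost plane of $\G$ for these $x$. Hence
\[
\overline X\supset\pi_C\delta W=\pi_C(\delta-1)W=\pi_CgP.
\]
The last equality holds because the kernel of $\delta-1$ on $W$ is $Z$, which has codimension $2$. Thus $\pi_Cgz_0\in\overline X$. Letting $z_0\to\xi$, we obtain the claim.

For $g\in\cG$, the vector $g\xi$ is null and $\pi g\xi$ is spacelike, so $\pi_Cg\xi$ is timelike. Hence $X$ contains a timelike vector. Next, a polynomial vanishing on $X$ vanishes on $\pi_C\cG\xi$, and therefore on $\pi_CG\xi$. The orbit $G\xi$ consists of all null vectors. Since the form on $W$ takes every real value on nonzero vectors, $\pi_CG\xi=C$.
\end{proof}

Let $n=\dim C$. We choose $v_1,\dots,v_n\in X$ such that $v_1$ is timelike and the Gram determinant of $v_1,\dots,v_j$ is nonzero for each $j$. This can be done inductively by Lemma~\ref{lem:X}, since at each step the determinant is a nonzero polynomial in $v_j$. We obtain a chain of nondegenerate subspaces
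\[
W=E_0\subset E_1\subset\dots\subset E_n=V,\qquad E_j\coloneqq W\oplus\spn(v_1,\dots,v_j).
\]
All of them have at least $3$ positive directions. For $j\ge1$, they have at least $2$ negative directions.

We show by induction that $\G_j\coloneqq\G\cap H_{E_j}$ is a lattice in $H_{E_j}$. This holds for $j=0$, since $\Sigma<\G_0$. Let $j\ge1$. As $v_j\in X$, the group $\G$ contains a boost $\beta$ in a plane $\spn(z,y)$, where $z\in W$ is timelike and $\pi_Cy=v_j$. This plane lies in $E_j$, so $\beta\in\G_j$. It meets $E_{j-1}$ in the line $\R z$, which is not null and hence is not preserved by $\beta$. Therefore $\beta$ does not preserve $E_{j-1}$. By the induction hypothesis and Theorem~\ref{thm:step}, $\G_j$ is a lattice in $H_{E_j}$.

For $j=n$, we conclude that $\G$ is a lattice in $G$. It is arithmetic by the theorem of Margulis \cite{Margulis}. This proves Theorem~\ref{thm:A}.\qed

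\section{Traces}\label{sec:traces}

In this section we prove Theorem~\ref{thm:B}. Thus $G=\SL(V)$, $m\ge5$, and $\G<G$ is a Zariski dense discrete subgroup containing $\Sigma$, with $\Lambda(\G)\not\subset\cD$.

Extend a $k$-basis of $W_k$ by a basis of $C$, and put $\mathbf G=\SL(V\otimes\CC)$. Let $\theta$ be a field automorphism of $\CC$ fixing $k$ pointwise, and let $g\mapsto g^\theta$ be its entrywise action on $\mathbf G$. This action fixes the elements of $\Sigma$, and $A_{g^\theta}=(A_g)^\theta$. We will use Proposition~\ref{prop:rat} to find a polynomial relation between $g$ and $g^\theta$.

Let $\disc(g)$ be the discriminant of the binary form $\det(sA_g+tB_g)$. If $g\in G$ and $\disc(g)\ne0$, then the set
\[
W_g\coloneqq\{w\in W\mid A_g^*w,\ B_g^*w\text{ are linearly independent}\}
\]
is the complement of a union of at most $m+1$ lines and the origin. Indeed, a vector outside $W_g$ is killed by a singular member of the pencil $sA_g^*+tB_g^*$, and a simple root gives a one-dimensional kernel.

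Fix linearly independent vectors $x_0,y_0\in W$, and define a polynomial map on $\mathbf G\times\mathbf G$ by
\[
\Phi(g,g')\coloneqq\disc(g)\cdot A_gx_0\wedge A_gy_0\wedge B_gx_0\wedge B_gy_0\wedge A_{g'}x_0.
\]

\begin{lemma}\label{lem:nonzero}
The map $\Phi$ is not identically zero. For each nonzero $\xi\in W$, neither is the map $g\mapsto A_g\xi\wedge B_g\xi$.
\end{lemma}

\begin{proof}
If $g$ preserves $W$ and $C$, then $B_g=A_gT$, where $T=(A_g^*A_g)^{-1}$. Up to scalars, the operators $T$ so obtained fill an open set of self-adjoint operators. A generic self-adjoint $T$ has simple spectrum, does not have $\xi$ as an eigenvector, and makes $x_0,y_0,Tx_0,Ty_0$ linearly independent. Since $\dim W>4$, we can then choose $g'$ with $\Phi(g,g')\ne0$.
\end{proof}

\begin{lemma}\label{lem:relation}
Let $g\in\G$ satisfy $\disc(g)\ne0$. Suppose that there are timelike vectors $z\in W_g$ and $z'\in W$ such that $\<z,A_gz'\>=\<z,B_gz'\>=0$. Then $\Phi(g,g^\theta)=0$.
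\end{lemma}

\begin{proof}
Consider
\[
Y\coloneqq\{(w,x,y)\in W_g\times W\times W\mid w\perp A_gx,\,A_gy,\,B_gx,\,B_gy\}.
\]
This is a vector bundle over $W_g$, and hence a connected real analytic manifold. The orthogonal complement of any four vectors of $W$ has dimension at least $m-3\ge2$, so it meets $W_g$. Therefore the projection $Y\to W\times W$ is onto. By Sard's theorem and analyticity, it is a submersion on a dense open subset of $Y$.

The open subset of $Y$ on which $w$ and $x$ are timelike contains $(z,z',0)$. So its image contains a nonempty open set $O\subset W\times W$. By Lemma~\ref{lem:boost}, the rational pairs $(x,y)$ which span a boost plane $P$ of $\Sigma$ are dense in $O$. For such a pair, Proposition~\ref{prop:rat} applies and shows that $A_gP+B_gP$ is rational. The complexification of this subspace is then $\theta$-invariant, so it contains $(A_gx)^\theta=A_{g^\theta}x$. Thus
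\[
A_gx\wedge A_gy\wedge B_gx\wedge B_gy\wedge A_{g^\theta}x=0.
\]
This polynomial identity in $(x,y)$ holds on a dense subset of $O$, and hence at $(x_0,y_0)$.
\end{proof}

To apply this lemma we need two equations to hold simultaneously, while the failure of antipodality supplies only one. We get both by using it twice. Fix a boost $\sigma\in\Sigma$, and null vectors $\xi,\eta\in W$ such that $\<\xi,\eta\>=1$, $\sigma\xi=\lambda\xi$ and $\sigma\eta=\lambda^{-1}\eta$, where $\lambda>1$.

\begin{lemma}\label{lem:product}
Let $g_1\in\cG_\xi$ and $g_2\in\cG_\eta$ satisfy $A_{g_1}\xi\wedge B_{g_1}\xi\ne0$ and $A_{g_2}\eta\wedge B_{g_2}\eta\ne0$. Then $\Phi(g,g^\theta)=0$ for $g=g_1g_2^{-1}$.
\end{lemma}

\begin{proof}
Put $h_n=g_1\sigma^ng_2^{-1}$, and define $F_n:W\times W\to\R^2$ by
\[
F_n(z,z')=\lambda^{-n}\big(\<z,A_{h_n}z'\>,\ \<z,B_{h_n}z'\>\big).
\]
As $n\to\infty$, we have $\lambda^{-n}\sigma^nv\to\<\eta,\pi v\>\xi$ and $\lambda^{-n}\sigma^{-n}v\to\<\xi,\pi v\>\eta$ for all $v\in V$. By \eqref{eqn:B}, the bilinear maps $F_n$ therefore converge to
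\[
F(z,z')=\big(\<z,A_{g_1}\xi\>\<B_{g_2}\eta,z'\>,\ \<z,B_{g_1}\xi\>\<A_{g_2}\eta,z'\>\big).
\]
The vector $A_{g_1}\xi$ is spacelike, and $B_{g_1}\xi$ is not a multiple of it. So there are infinitely many pairwise nonproportional timelike vectors $z$ orthogonal to $A_{g_1}\xi$ but not to $B_{g_1}\xi$. Likewise, there is a timelike vector $z'$ orthogonal to $A_{g_2}\eta$ but not to $B_{g_2}\eta$. Each such pair $(z,z')$ is a zero of $F$ at which $F$ is a submersion, and hence it is a limit of zeros of the maps $F_n$.

Apply this to $m+2$ choices of $z$. For all large $n$, we obtain $m+2$ zeros of $F_n$ which are pairs of timelike vectors with pairwise nonproportional first entries. If $\disc(h_n)\ne0$, one of these first entries lies in $W_{h_n}$, and Lemma~\ref{lem:relation} gives $\Phi(h_n,h_n^\theta)=0$. If $\disc(h_n)=0$, the same equality is trivial.

Since $h_n^\theta=g_1^\theta\sigma^n(g_2^\theta)^{-1}$, the quantity $\Phi(h_n,h_n^\theta)$ is a vector-valued Laurent polynomial in $\lambda^n$. It vanishes for all large $n$, and therefore also for $n=0$.
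\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\mathbf L$ be the Zariski closure of $\{(\g,\g^\theta)\mid\g\in\G\}$ in $\mathbf G\times\mathbf G$. Suppose that $\mathbf L=\mathbf G\times\mathbf G$. This variety is irreducible, so by Corollary~\ref{cor:cover} the set $\{(g,g^\theta)\mid g\in\cG_\eta\}$ is Zariski dense in it. By Corollary~\ref{cor:cover} and Lemma~\ref{lem:nonzero}, there is $g_1\in\cG_\xi$ with $A_{g_1}\xi\wedge B_{g_1}\xi\ne0$. Lemma~\ref{lem:product} now shows that $\mathbf G\times\mathbf G$ is the union of the zero sets of the two maps
\[
(g,g')\mapsto A_g\eta\wedge B_g\eta,\qquad(g,g')\mapsto\Phi\big(g_1g^{-1},\,g_1^\theta g'^{-1}\big).
\]
This contradicts Lemma~\ref{lem:nonzero}.

Thus $\mathbf L$ is a proper subgroup. It projects onto both factors, so its Lie algebra is the graph of an automorphism $\varphi$ of the simple Lie algebra of $\mathbf G$. Since $\mathbf L$ normalizes its Lie algebra, $\Ad(\g^\theta)=\varphi\Ad(\g)\varphi^{-1}$ for all $\g\in\G$. Hence $\theta$ fixes $\tr\Ad(\g)$. As $\theta$ was an arbitrary automorphism of $\CC$ over $k$, these traces lie in $k$.
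\end{proof}

\section{Consequences of Theorems \ref*{thm:A} and \ref*{thm:B}}\label{sec:cons}

\subsection{Criteria for being a lattice}

\begin{corollary}\label{cor:lattice}
Let $\G<\SO_0(p,q)$, $q\ge2$, be a Zariski dense discrete subgroup. Each of the following conditions implies that $\G$ is an arithmetic lattice:
\begin{enumerate}[label=(\roman*)]\itemsep0em
\item $\G$ contains $\Sigma$ and acts minimally on the Furstenberg boundary.
\item $\G$ contains $\Sigma$, and $m=p$.
\item $\G$ contains a lattice of simplest type in $H_E$, where $E\subset V$ has signature $(a,b)$ with $a\ge3$ and $b\ge2$.
\end{enumerate}
\end{corollary}

In (iii), ``simplest type'' is defined as in Section~\ref{sec:boosts}, with $E$ in place of $W$.

\begin{proof}
In case (i), $\Lambda(\G)$ consists of all null lines. Since $C$ contains a timelike vector, not all of them lie in $\cD$. In case (ii), $C$ is negative definite, so the null lines in $\cD$ are contained in $W$, whereas $\Lambda(\G)$ spans $V$. In case (iii), take for $W$ a rational subspace of $E$ of signature $(3,1)$. Then $\G\cap H_W$ is a lattice of simplest type, and $\Lambda(\G)$ contains all null lines of $E$, not all of which lie in $\cD$. In each case, Theorem~\ref{thm:A} applies.
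\end{proof}

\begin{remark}\label{rem:sharp}
The set $\cD$ in Theorem~\ref{thm:A} is optimal. Suppose that $\Sigma$ is cocompact, hence Anosov, and that $p>m$. The null lines antipodal to $\Lambda(\Sigma)$ then form a nonempty open set of null lines, which is dense among the null lines in $\cD$. Any nonempty open subset of it contains the limit set of a Zariski dense Anosov Schottky group $\Delta$. By \cite[Theorem 1.3]{DKL}, which is also a consequence of \cite{DK}, suitable finite index subgroups of $\Sigma$ and $\Delta$ generate an Anosov subgroup isomorphic to their free product. This subgroup is Zariski dense and is not a lattice.
\end{remark}

\subsection{Discrete overgroups of Anosov subgroups}

We now consider Anosov subgroups whose limit sets leave no room for the first alternative of Theorems~\ref{thm:A} and~\ref{thm:B}.

\begin{theorem}\label{thm:over}
Let $\G_0<G$ be a Zariski dense discrete subgroup containing $\Sigma$. Assume one of the following:
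\begin{enumerate}[label=(\alph*)]\itemsep0em
\item $G=\SO_0(p,q)$, and $\G_0$ is Anosov with limit set homeomorphic to $S^{p-1}$.
\item $G=\SL(V)$, $m\ge5$, and $\G_0$ acts cocompactly on a strictly convex domain $\Omega\subset\PP(V)$.
\end{enumerate}
Let $\G<G$ be a discrete subgroup containing $\G_0$ with infinite index. Then, in case (a), $\G$ is an arithmetic lattice, and in case (b), all adjoint traces of $\G$ lie in $k$.
\end{theorem}

Both cases rely on the following observation.

\begin{lemma}\label{lem:sign}
Let $\G<G$ be Zariski dense, with $\Lambda(\G)\subset\cD$. Let $S\subset V\setminus\{0\}$ be a set which projects into $\Lambda(\G)$, and suppose that $S\setminus gC$ is connected for all $g\in\G$. Then no linear form $\phi$ with $[\phi]\in\Lambda^*(\G)$ takes both positive and negative values on $S$.
\end{lemma}

\begin{proof}
Suppose that $\phi(x_+)>0>\phi(x_-)$ for some $x_\pm\in S$. Fix a null vector $\xi\in W$. By Lemma~\ref{lem:cover}, applied to the dual action, there is $g\in\G$ such that the two numbers $\<\xi,\pi g^{-1}x_\pm\>$ are nonzero and have opposite signs. Since $\Lambda(\G)$ is $\G$-invariant and lies in $\cD$, the map $\pi g^{-1}$ sends $S\setminus gC$ into the set $\{w\in W\setminus\{0\}\mid\<w,w\>\le0\}$. This set has two components, and $\<\xi,\cdot\>$ is nonnegative on one and nonpositive on the other. This contradicts the connectedness of $S\setminus gC$.
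\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:over}]
By Theorems~\ref{thm:A} and~\ref{thm:B}, it suffices to show that $\Lambda(\G)\subset\cD$ would force $\G_0$ to have finite index in $\G$. We assume this inclusion. We will use the fact that a closed subset of topological dimension at most $n-2$ does not separate $S^n$.

\medskip
\noindent\emph{Case (a).} Since $p\ge3$, the sphere $\Lambda(\G_0)$ is simply connected. So it lifts homeomorphically to a set $S$ of null vectors in $S^{p-1}\times S^{q-1}\subset\R^p\oplus\R^q=V$. By antipodality, $\<u,u'\>\ne0$ for distinct $u,u'\in S$. The sign is constant, because the space of such pairs is connected. It is negative, because $S$ contains a connected lift of the sphere $\Lambda(\Sigma)$.

Two null vectors whose components in $\R^p$ are positively proportional have nonnegative pairing. Hence $S$ projects injectively to $S^{p-1}$. By invariance of domain, $S$ is the graph of a map $f:S^{p-1}\to S^{q-1}$. The same injectivity argument, applied in the space $gC$ of signature $(p-m,q-1)$, embeds $S\cap gC$ in $S^{p-m-1}$. As $m\ge3$, the set $S\setminus gC$ is connected.

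Let $\zeta=(x,y)\in S^{p-1}\times S^{q-1}$ represent a point outside $\Lambda(\G_0)$, so that $y\ne f(x)$ and $-y\ne f(-x)$. Then
\[
\<\zeta,(x,f(x))\>=1-y\cdot f(x)>0,\qquad\<\zeta,(-x,f(-x))\>=-1-y\cdot f(-x)<0.
\]
By Lemma~\ref{lem:sign}, $[\zeta]\notin\Lambda(\G)$. Therefore $\Lambda(\G)=\Lambda(\G_0)$.

Suppose now that there is a sequence $g_n\in\G$ with pairwise distinct cosets $\G_0g_n$. Fix three distinct points $u_1,u_2,u_3\in S$. The word-hyperbolic group $\G_0$ acts cocompactly on the triples of distinct points of its boundary. So we may assume that the points $[g_nu_i]$ converge to three distinct, and hence pairwise nonorthogonal, points of $\Lambda(\G_0)$. The pairings $\<g_nu_i,g_nu_j\>$, $i\ne j$, are nonzero constants. Hence the products $\|g_nu_i\|\,\|g_nu_j\|$, and therefore the norms $\|g_nu_i\|$, are bounded away from $0$ and $\infty$. For any $u\in S$, each accumulation point of $[g_nu]$ lies in $\Lambda(\G_0)$, so it is nonorthogonal to one of the three limit points. Since the pairings $\<g_nu,g_nu_i\>$ are constant, the sequence $g_nu$ is bounded. As $S$ spans $V$, the sequence $g_n$ is bounded, contrary to discreteness.

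\medskip
\noindent\emph{Case (b).} By \cite{Benoist}, the group $\G_0$ is Anosov, $\Lambda(\G_0)=\partial\Omega$, and $\Lambda^*(\G_0)$ is the set of supporting hyperplanes of $\Omega$. Let $S$ be the set of Euclidean unit vectors in the boundary of a convex cone over $\Omega$. It is a sphere of dimension $\dim V-2$, and $S\cap gC$ has dimension at most $\dim V-m-2$. By Lemma~\ref{lem:sign}, the hyperplanes in $\Lambda^*(\G)$ all miss $\Omega$. On the other hand, every point outside $\Omega$ lies on a supporting hyperplane of $\Omega$. So $\Omega$ is the complement of the union of the hyperplanes in $\Lambda^*(\G)$, and hence it is $\G$-invariant. The discrete group $\G$ preserves the Hilbert metric, so it acts properly on $\Omega$. Since $\G_0$ acts cocompactly, it has finite index in $\G$.
\end{proof}

\begin{corollary}\label{cor:max}
Let $\G_0$ be as in Theorem~\ref{thm:over}, and suppose that some element of $\G_0$ has transcendental adjoint trace. Then the stabilizer $\G_1$ of $\Lambda(\G_0)$ in $G$ contains $\G_0$ with finite index, and every discrete subgroup of $G$ containing $\G_0$ is contained in $\G_1$. In particular, $\G_1$ is both Anosov and a maximal discrete subgroup.
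\end{corollary}

\begin{proof}
The adjoint traces of an arithmetic lattice are algebraic. So, by Theorem~\ref{thm:over}, $\G_0$ has finite index in each of its discrete overgroups. Such an overgroup has the same limit set as $\G_0$, and hence lies in $\G_1$. The group $\G_1$ is itself discrete, being a proper closed Zariski dense subgroup of $G$. Finally, the Anosov property passes to finite index overgroups.
\end{proof}

\subsection{Examples}

It remains to exhibit groups to which Corollary~\ref{cor:max} applies. We use the bending construction of Johnson and Millson \cite{JM}; Zariski dense bendings in $\SO_0(p,q)$ appear in the work of Beyrer and Kassel \cite[Appendix A]{BK}.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
If $G=\SO_0(p,q)$, put $n=p$ and $r=q-1$, and let $e_1,\dots,e_r$ be an orthogonal basis of the orthogonal complement of $\R^{n,1}$ in $V$. If $G=\SL(d,\R)$, put $n=d-1$, $r=1$ and $V=\R^{n,1}$. By \cite{Millson,Lubotzky}, there is a closed orientable arithmetic hyperbolic $n$-manifold $M$ of simplest type which contains $r$ disjoint, connected, two-sided, embedded, closed totally geodesic hypersurfaces whose union has connected complement.

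The group $\pi_1M<\SO_0(n,1)$ is a multiple HNN extension of the fundamental group $\Delta$ of this complement. Its stable letters $\tau_i$ conjugate the hypersurface groups $\Sigma_i<\Delta$ into $\Delta$. Each $\Sigma_i$ is a lattice of simplest type in $H_{W_i}$, where $W_i$ is the orthogonal complement in $\R^{n,1}$ of a spacelike vector $\nu_i$. We take $\Sigma=\Sigma_1$, with $C=\R\nu_1$ in the linear case. Then $m=n-1$ is at least $3$ in the orthogonal case and at least $5$ in the linear case.

In the orthogonal case, let $b_i(t)$ be the one-parameter group of boosts in $\spn(\nu_i,e_i)$. In the linear case, let $b_1(t)$ act by $e^t$ on $W_1$ and by $e^{-nt}$ on $\nu_1$. Since $b_i(t)$ centralizes $\Sigma_i$, the formulas
\[
\rho_t|_\Delta=\mathrm{id},\qquad\rho_t(\tau_i)=\tau_i\,b_i(t)
\]
define an analytic family of representations $\rho_t:\pi_1M\to G$ whose images contain $\Sigma$. For small $t$, these images satisfy (a) or (b) of Theorem~\ref{thm:over}. In the orthogonal case, this follows from the stability of Anosov representations \cite{GW}. In the linear case, it follows from \cite{Koszul} and \cite{Benoist}.

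We check that $\rho_t$ has Zariski dense image for $t\ne0$. The group $\Delta$ contains lattices in the stabilizers of two distinct hyperplanes, so it is Zariski dense in $\SO_0(n,1)$. The Zariski closure of the image of $\rho_t$ therefore contains $\SO_0(n,1)$, hence the elements $\tau_i$ and $b_i(t)$, and hence the one-parameter groups $b_i$. As $\mathfrak{so}(n,1)$-modules,
\[
\mathfrak{so}(p,q)=\mathfrak{so}(n,1)\oplus(\R^{n,1}\otimes\R^r)\oplus\mathfrak{so}(r),\qquad
\mathfrak{sl}(d,\R)=\mathfrak{so}(n,1)\oplus\operatorname{Sym}^2_0(\R^{n,1}).
\]
In each case, the generators of the groups $b_i$ generate the second summand as a module, and the first two summands generate the Lie algebra. This gives Zariski density.

Consequently, $\Ad\rho_t$ is irreducible for $t\ne0$, while $\Ad\rho_0$ is semisimple and reducible. Their characters differ, so there is $\g\in\pi_1M$ for which the analytic function $t\mapsto\tr\Ad\rho_t(\g)$ is nonconstant. Its value is transcendental for all but countably many $t$. For every small such $t\ne0$, Corollary~\ref{cor:max} provides a Zariski dense Anosov subgroup $\G_t\supset\rho_t(\pi_1M)$ which is a maximal discrete subgroup of $G$. Each $\G_t$ has only countably many adjoint traces, so these groups form uncountably many conjugacy classes. Finally, a subgroup strictly containing $\G_t$ is Zariski dense and not discrete, and hence it is dense.
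\end{proof}

\end{document}
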